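\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\bP{\mathbf P}
\newcommand\cK{\mathcal K}
\newcommand\eps{\varepsilon}
\newcommand{\scal}[1]{\langle #1\rangle}

\begin{document}

\title{On exponential decay for the planar Ising model\\ with an arbitrary random field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove exponential decay of correlations for the two-dimensional random field Ising model at every positive temperature, for every non-degenerate distribution of the field. Thus an arbitrarily weak Bernoulli field suffices. When the distribution consists of finitely many atoms and a H\"older continuous part, the decay is uniform in the temperature and also holds at zero temperature.

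\medskip
\noindent{\bf R\'esum\'e.}
Nous \'etablissons la d\'ecroissance exponentielle des corr\'elations pour le mod\`ele d'Ising en champ al\'eatoire en dimension deux, \`a toute temp\'erature strictement positive et pour toute loi non d\'eg\'en\'er\'ee du champ. Un champ de Bernoulli arbitrairement faible suffit donc. Lorsque la loi se compose d'un nombre fini d'atomes et d'une partie h\"old\'erienne, la d\'ecroissance est uniforme en la temp\'erature et vaut aussi \`a temp\'erature nulle.
\end{abstract}

\section{Results}

The random field Ising model in a finite set $\Lambda\subset\Z^2$ is the system of spins $\sigma_x=\pm1$ with energy
\begin{equation}
H_\Lambda(\sigma)=-\sum_{xy}\sigma_x\sigma_y-\sum_{x\in\Lambda}h_x\sigma_x .
\end{equation}
The first sum runs over the nearest-neighbor edges that meet $\Lambda$, and the spins outside $\Lambda$ are fixed by a boundary condition. The $h_x$ are independent real random variables with a common law $\nu$. We only assume that $\nu$ is non-degenerate, that is, not a point mass. The basic example is the Bernoulli (or bimodal) field, where $h_x=\pm h_*$ with equal probabilities. We write $\P$ and $\E$ for probability and expectation with respect to the field.

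For $0<\beta<\infty$, let $\mu^\pm_\Lambda=e^{-\beta H_\Lambda}/Z^\pm_\Lambda$ be the Gibbs measure with all spins outside $\Lambda$ equal to $\pm1$. For $\beta=\infty$ we take the limit of these measures. It is the uniform measure on the ground states, which need not be unique if $\nu$ has atoms. We write $|x|$ for the sup norm, $\Lambda_L(x)=\{y\in\Z^2:|y-x|\le L\}$, and $\Lambda_L=\Lambda_L(0)$. The influence of the boundary is measured by
\begin{equation}
D_x^\Lambda=\mu_\Lambda^+\{\sigma_x=1\}-\mu_\Lambda^-\{\sigma_x=1\},\qquad m(L)=\E\, D_0^{\Lambda_L}.
\end{equation}
By monotonicity, $D^\Lambda_x$ bounds the effect at $x$ of any change of the boundary condition.

\begin{theorem}\label{thm1}
For every non-degenerate $\nu$ and every $0<\beta<\infty$ there are $C=C(\nu,\beta)<\infty$ and $c=c(\nu,\beta)>0$ such that
\begin{equation}\label{decay}
m(L)\le Ce^{-cL}\quad\text{for all $L\ge0$}.
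\end{equation}
Moreover, for $\P$-a.e.\ field there is a unique infinite volume Gibbs state $\scal{\cdot}$, and
\begin{equation}\label{corr}
\E\,\big|\scal{\sigma_x\sigma_y}-\scal{\sigma_x}\scal{\sigma_y}\big|\le Ce^{-c|x-y|}\quad\text{for all $x,y\in\Z^2$}.
\end{equation}
\end{theorem}

The second theorem reaches zero temperature. It covers Bernoulli fields of any strength, all other finitely supported laws, and all laws with a bounded density.

\begin{theorem}\label{thm2}
Let $\nu=\nu_0+\nu_1$ be non-degenerate, where the measure $\nu_0$ has finite support and the measure $\nu_1$ satisfies $\nu_1(I)\le C_1|I|^\alpha$ for all intervals $I$, with some $C_1<\infty$ and $\alpha\in\,]0,1]$. (Either part may vanish.) Then \eqref{decay} holds for all $0<\beta\le\infty$, with $C$ and $c$ depending only on $\nu$.
\end{theorem}

We do not know whether the additional hypothesis in Theorem~\ref{thm2} can be removed.

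Imry and Ma \cite{IM} predicted that an arbitrarily weak random field destroys the ordered phase of the planar Ising model. Aizenman and Wehr \cite{AW} proved this for a wide class of laws, without a rate of decay. For \emph{Gaussian} fields, a first rate was obtained by Chatterjee \cite{Ch}, a power law by Aizenman and Peled \cite{AP}, and exponential decay at all temperatures by Ding and Xia \cite{DX} and by Aizenman, Harel and Peled \cite{AHP}. The last three works shift the field in a box of side $L$ by an amount of order $1/L$ or less. This has a bounded cost for a Gaussian field, but it takes a Bernoulli field out of its support.

The extension to other laws was already raised in \cite{Ch}. For Bernoulli fields, exponential decay was known when the field is strong \cite{CJN}, and above the critical temperature of the pure model \cite{CJN,DSS}. To our knowledge, no rate of decay was known for a weak Bernoulli field at low temperature.

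The same obstruction, the lack of a density to average over, arises for random Schr\"odinger operators. Germinet, Hislop and Klein \cite{GHK} overcame it for Poisson potentials by doubling the density of the process and recovering the original process with fair coins. The coins sit on ``free sites'' in the sense of Bourgain and Kenig \cite{BK}. Eigenvalues are monotone in the coins, unique continuation bounds the effect of each coin from below, and Sperner's lemma does the averaging. (Bernoulli variables are extracted from general laws in \cite{AGKW}.) We carry this idea over to the Ising model. We draw the field twice at each site and let a fair coin choose. The free energy difference $\log(Z^+_\Lambda/Z^-_\Lambda)$ takes the place of the eigenvalue, and the effect of a coin is bounded from below in terms of $-\log(1-D^\Lambda_x)$, uniformly as $\beta\to\infty$.

The overall plan is that of \cite{DX,AHP}: a bound on crossing probabilities makes disagreement paths tortuous, by the method of Aizenman and Burchard \cite{AB}, and tortuosity forces fast decay. The relation between surface tension and disagreement comes from \cite{AP,AHP}. What is new is the replacement of the Gaussian arguments (Lemmas~\ref{lemone}--\ref{lemcircuit}), the weighted bound on the surface tension (Lemma~\ref{lemtension}), and the treatment of nearly degenerate ground states in Theorem~\ref{thm2}.

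The second part of Theorem~\ref{thm1} follows from the first. Indeed, $m(L)\to0$ makes the maximal and minimal Gibbs states coincide almost surely. For $x\ne y$, conditioning on $\sigma_y$ shows that the covariance in \eqref{corr} is at most $D_x^{\Lambda_{|x-y|-1}(x)}$ in absolute value.

The next section contains complete proofs. Both theorems are deduced from Proposition~\ref{prop}, which holds for every $\nu$, uniformly at low temperature.

\section{The proofs}

From now on $c,C$ are positive constants which depend only on $\nu$ and may change from line to line. We take $\beta<\infty$ until the last sentence of the proof. We use the Markov property, the FKG inequality, and the monotonicity of Gibbs measures in the boundary condition and in the field \cite[Chapter~3]{FV}. We also use the Fortuin--Kasteleyn expansion and the Edwards--Sokal coupling for the Ising model without a field \cite[Section~1.4]{G}.

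\paragraph{Two replicas.}
We use the cluster representation of Chayes, Machta and Redner \cite{CMR}. Fix the field. Under $\bP_\Lambda$, take independently $\sigma$ with law $\mu^+_\Lambda$, $\sigma'$ with law $\mu_\Lambda^-$, and for each edge $e$ meeting $\Lambda$ a variable $U_e\in\{0,1\}$ with mean $1-e^{-4\beta}$. Put $\tau=(\sigma-\sigma')/2$, so that $\tau=1$ outside $\Lambda$. An edge $xy$ is \emph{open} if $U_{xy}=1$ and $\tau_x=\tau_y=1$. Let $\cK$ be the graph formed by the open paths that reach $\Lambda^c$. It is an increasing function of $(\sigma,-\sigma',U)$, and $\bP_\Lambda$ satisfies the FKG inequality in these variables. We set
\begin{equation}
v_x^\Lambda=-\log(1-D_x^\Lambda)\ge D^\Lambda_x,\qquad F_\Lambda=\log\frac{Z_\Lambda^+}{Z_\Lambda^-},\qquad\text{so that}\quad \frac{\partial F_\Lambda}{\partial h_x}=2\beta D^\Lambda_x\ge0 .
\end{equation}

Given concentric boxes $B\subsetneq\Lambda$, let $A=\Lambda\setminus B$, and define the \emph{surface tension}
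\[
\theta=-\log\bP_A\{\text{no open path joins $B$ to $\Lambda^c$}\}\in\,]0,\infty[ .
\]
It depends only on the field $h_A$ in $A$. We say that $S\subset A$ \emph{blocks} if every open path from $B$ to $\Lambda^c$ meets $S$.

\begin{lemma}\label{lemrep}
{\rm(i)} $D^\Lambda_x=\bP_\Lambda\{x\in\cK\}$.

{\rm(ii)} Let $\Lambda^1,\dots,\Lambda^n\subset\Lambda$ be pairwise disjoint and non-adjacent. Let $\mathcal E_i$ be an increasing property of the part of $\cK$ in $\Lambda^i$. Then $\bP_\Lambda(\bigcap_i\mathcal E_i)\le\prod_i\bP_{\Lambda^i}(\mathcal E_i)$. In particular, $D_x^\Lambda$ and $v_x^\Lambda$ decrease as $\Lambda$ grows.

{\rm(iii)} For fixed $h_A$, the values of $F_\Lambda$ as $h_B$ varies lie in an interval of length $\theta$.

{\rm(iv)} For every $S\subset A$ we have $\bP_A\{S\text{ blocks}\}\le\exp\big(-\theta+\sum_{x\in S}v_x^A\big)$.
\end{lemma}

\begin{proof}
Let $\rho=(\sigma+\sigma')/2$. Then $\sigma_x\sigma_y+\sigma'_x\sigma'_y=2\rho_x\rho_y+2\tau_x\tau_y$, and the field couples only to $\rho$. Given $\rho$, therefore, $\tau$ is an Ising model on $\{\rho=0\}$ at inverse temperature $2\beta$, with no field and with plus boundary condition. The edges with $U_{xy}=1$ and $\tau_x=\tau_y\ne0$ are its Edwards--Sokal bonds. Clusters that do not reach $\Lambda^c$ have symmetric signs, so $\tau_x$ has mean $\bP_\Lambda\{x\in\cK\}$. This mean is also $D^\Lambda_x$, which gives (i).

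For (ii), note that an open path from a site of $\Lambda^i$ to $\Lambda^c$ must leave $\Lambda^i$. Hence the part of $\cK$ in $\Lambda^i$ can only grow if we compute it as in the volume $\Lambda^i$, with $\tau$ reset to $1$ outside $\Lambda^i$. Now condition on both replicas outside $\bigcup_i\Lambda^i$, and use the Markov property and monotonicity in the boundary condition.

For (iii), let $Z^{st}$ be the partition function in $A$ with spins $s$ on $\Lambda^c$ and $t$ on $B$. The increasing function $F_\Lambda$ tends to $\log(Z^{++}/Z^{-+})$ as $h_B\to+\infty$, and to $\log(Z^{+-}/Z^{--})$ as $h_B\to-\infty$. Write $Z^{++}Z^{--}$ and $Z^{+-}Z^{-+}$ as sums over $(\rho,\tau)$. They differ only in that $\tau=1$ on $B$ in the first and $\tau=-1$ on $B$ in the second. So the Fortuin--Kasteleyn expansion of the second is that of the first, restricted to bond configurations which do not join $B$ to $\Lambda^c$. Thus $Z^{+-}Z^{-+}=e^{-\theta}Z^{++}Z^{--}$, which gives (iii).

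Finally, the events $\{S\text{ blocks}\}$ and $\{x\notin\cK\}$, $x\in S$, are decreasing. Together they exclude an open path from $B$ to $\Lambda^c$. Hence (iv) follows from (i) and the FKG inequality.
\end{proof}

If $\beta\le\frac1{16}$, then $U_e$ has mean at most $\frac14$, and counting self-avoiding paths gives $m(L)\le(3/4)^L$. \emph{We assume from now on that $\beta\ge\frac1{16}$.} Given its neighbors, a spin takes a value $s$ with $sh_x\le0$ with probability at least $(1+e^{8\beta})^{-1}$. Since
\begin{equation}\label{oneminusD}
1-D_x^\Lambda=\mu_\Lambda^+\{\sigma_x=-1\}+\mu^-_\Lambda\{\sigma_x=1\},
\end{equation}
it follows that
\begin{equation}\label{vmax}
v_x^\Lambda\le8\beta+\log2\le20\beta .
\end{equation}

\paragraph{Free sites.}
Since the support of $\nu$ contains two points, we can fix $\eps,\kappa\in\,]0,1]$ such that
\begin{equation}\label{kappa}
\kappa^+(s)+\kappa^-(s)\ge\kappa\ \text{ for all $s\in\R$},\qquad\text{where}\quad\kappa^\pm(s)=\nu\{s':\pm(s'-s)\ge\eps\}.
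\end{equation}
We first bound from below the effect of a single site.

\begin{lemma}\label{lemone}
The function $\log\big(D^\Lambda_x/(1-D^\Lambda_x)\big)$ is $2\beta$-Lipschitz in $h_x$. If $h_x$ is changed by at least $\eps$, then $F_\Lambda$ changes by at least $\eps v^\Lambda_x/40$, where $v_x^\Lambda$ is computed before the change.
\end{lemma}

\begin{proof}
We drop the indices. The derivative of $p^\pm=\mu^\pm\{\sigma_x=1\}$ in $h_x$ is $2\beta p^\pm(1-p^\pm)$. Hence $D'=2\beta D(1-p^+-p^-)$, and $|D'|\le2\beta D(1-D)$ by \eqref{oneminusD}. This is the first assertion.

After a change of $h_x$ by $\pm u$ we thus have $D/(1-D)\ge(e^v-1)e^{-2\beta u}$. Integrating $2\beta D$ shows that $F$ changes by at least
\[
\phi(u)=v-\log\big(1+(e^v-1)e^{-2\beta u}\big).
\]
The function $\phi$ is increasing and concave, with $\phi(0)=0$. By \eqref{vmax}, $\phi(20)\ge v-ve^{v-40\beta}\ge v/2$. So $\phi(\eps)\ge\eps v/40$.
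\end{proof}

The next estimate plays the role of the Wegner estimate in \cite{BK,GHK}.

\begin{lemma}\label{lemsperner}
For concentric boxes $B\subsetneq\Lambda$ we have
$\sum_{x\in B}\E\{v_x^\Lambda\,|\,h_A\}\le C\,\theta\,|B|^{1/2}$.
\end{lemma}

\begin{proof}
Fix $h_A$. For each $x\in B$ draw two independent values from $\nu$ and an independent fair coin $\omega_x=\pm1$. Let $h_x$ be the larger value if $\omega_x=1$ and the smaller one otherwise, and let $h_x'$ be the value not chosen. Then $h_x$ and $h'_x$ are independent with law $\nu$.

Given the pairs of values, $F_\Lambda$ is an increasing function of the coins. Let $\nabla_xF\ge0$ be the difference between its values at $\omega_x=1$ and $\omega_x=-1$. Let $F_0$ be the midpoint of the interval in Lemma~\ref{lemrep}(iii). Then
\begin{equation}\label{sperner}
\sum_{x\in B}\E\,\nabla_xF=2\,\E\Big\{(F_\Lambda-F_0)\sum_{x\in B}\omega_x\Big\}\le\theta\,|B|^{1/2}.
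\end{equation}
(This is the standard bound on the total influence of a monotone function, the analytic counterpart of Sperner's lemma; cf.\ \cite[Chapter~2]{O}.) On the other hand, $\nabla_xF$ is the size of the change in $F_\Lambda$ when $h_x$ is replaced by $h'_x$. So $\E\,\nabla_xF\ge\frac{\kappa\eps}{40}\E\, v_x^\Lambda$ by \eqref{kappa} and Lemma~\ref{lemone}.
\end{proof}

\paragraph{An a priori estimate.}
Let $\mathcal C_r(z)$ be the event that $\cK$ contains a circuit in $\Lambda_{4r}(z)\setminus\Lambda_r(z)$ surrounding $\Lambda_r(z)$. If such circuits were very likely, then raising the field at a few random sites of a large box $B$ would increase $F_\Lambda$ by more than the surface tension allows. This gives the following estimate.

\begin{lemma}\label{lemcircuit}
There are an integer $K\ge10$ and $\delta\in\,]0,1[$, depending only on $\nu$, such that
\[
\E\,\bP_{\Lambda_{4Kr}}(\mathcal C_r(0))\le1-\delta\quad\text{for all integers $r\ge1$}.
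\]
\end{lemma}

\begin{proof}
Suppose that the inequality fails for some $r$ and $\beta$. We will reach a contradiction by taking $K$ large and then $\delta$ small. In this proof $c$ does not depend on $K$, while $C_K$ depends only on $K$.

Let $B=\Lambda_{Kr}$, $\Lambda=\Lambda_{3Kr}$, and let $\lambda>0$ be a median of $\theta$. Tile $\Z^2$ by the cells $Q=z+[0,r[^2$, $z\in r\Z^2$, and put $\hat Q=\Lambda_{4r}(z)$. A cell is \emph{inner} if $\hat Q\subset B$. There are between $K^2$ and $4K^2$ inner cells.

\smallskip
\emph{Step 1: local weights.} For $x\in Q$ set
\[
\bar v_x=\min\big(1,v_x^{\hat Q}/\lambda\big),\qquad
u_x=\frac{\bar v_x}{\max\big(1,r^{-1}\sum_{y\in Q}\bar v_y\big)},
\]
and let
\[
X_Q=\frac1r\sum_{x\in Q}u_x=\min\Big(1,\frac1r\sum_{x\in Q}\bar v_x\Big),\qquad X_Q^\pm=\frac1r\sum_{x\in Q}\kappa^\pm(h_x)u_x .
\]
The variables $X_Q,X_Q^\pm$ lie in $[0,1]$. They depend only on the field in $\hat Q$, and their laws do not depend on $Q$.

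Each square $S_j=\{|x|=2Kr+j\}$, $0\le j<r$, always blocks. These squares are covered by at most $40K$ cells, all with $\hat Q\subset A$. By Lemma~\ref{lemrep}(ii) and (iv), $\theta\ge\lambda$ implies $\sum_{x\in S_j}\bar v_x\ge1$ for each $j$. Averaging over $j$, it implies that the sum of $X_Q$ over the covering cells is at least $1$. Hence $\E X_Q\ge1/(80K)$.

Replacing $h$ by $-h$ and $(\sigma,\sigma')$ by $(-\sigma',-\sigma)$ preserves $\tau$, $\eps$ and $\kappa$, and exchanges $X_Q^+$ with $X_Q^-$. By \eqref{kappa} we may therefore assume that
\[
\xi:=\E X_Q^+\ge\frac{\kappa}{160K}.
\]

\smallskip
\emph{Step 2: raising the field.} Give each $x\in B$ an independent Poisson clock of rate one. When it rings, draw a fresh value $s$ from $\nu$ and replace $h_x$ by $\max(h_x,s)$. This defines an increasing process $h(t)$ with $h(0)=h$ and with $h_A$ unchanged. We run it up to the time $t_1=\sqrt\xi/(30r)$.

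The maximum of $n$ independent samples of $\nu$ has density at most $n$ with respect to $\nu$. So $h_x(t)$ has a density between $1-t$ and $1+t$. The joint density for $n$ sites thus has second moment at most $e^{nt^2}$. Since $|\hat Q|\le81r^2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{stable}
\big|\E X_Q^+(h(t))-\xi\big|\le\sqrt\xi\,\big(e^{81r^2t^2}-1\big)^{1/2}\le\xi/2\quad\text{for $t\le t_1$}.
\end{equation}

Call a ring at $(x,t)$ \emph{effective} if $t\le t_1$, the site $x$ lies in an inner cell, and $s\ge h_x(t-)+\eps$. Let $Y$ be the sum of $u_x(h(t-))$ over the effective rings. Its compensator is
\[
r\int_0^{t_1}\sum_{Q\text{ inner}}X_Q^+(h(t))\,\mathrm dt\le4K^2,
\]
and its jumps are at most $1$. Together with \eqref{stable}, this yields
\begin{equation}\label{Ybig}
\E Y\ge\tfrac12K^2rt_1\xi\ge c\sqrt K,\qquad \E Y^2\le C_K .
\end{equation}
Note that $Y$ is independent of $\theta$.

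Call a field \emph{good} if $\bP_\Lambda(\mathcal C_r(z))\ge\frac78$ for the corner $z$ of every inner cell. For these $z$ we have $\Lambda\subset\Lambda_{4Kr}(z)$. By our supposition and Lemma~\ref{lemrep}(ii), $h$ fails to be good with probability at most $32K^2\delta$. The bound on the density then gives
\begin{equation}\label{notgood}
\P\{h(t)\text{ is not good}\}\le C_K\sqrt\delta\quad\text{for each $t\le t_1$}.
\end{equation}

\smallskip
\emph{Step 3: the effect of a ring.} Let $x$ lie in an inner cell $Q$ with corner $z$. For every field,
\begin{equation}\label{mult}
D_x^\Lambda\ge\bP_\Lambda(\mathcal C_r(z))\,D_x^{\hat Q}.
\end{equation}
To see this, condition on the outermost open circuit $\gamma$ in $\hat Q\setminus\Lambda_r(z)$ surrounding $\Lambda_r(z)$, and on the variables outside $\gamma$. These determine whether $\mathcal C_r(z)$ occurs, and if it does then $\gamma\subset\cK$. The variables inside $\gamma$ have law $\bP_{\operatorname{int}\gamma}$. So $x$ is joined to $\gamma$ with probability $D_x^{\operatorname{int}\gamma}\ge D_x^{\hat Q}$, and \eqref{mult} follows.

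Suppose now that $h(0)$ and $h(t_1)$ are good, and consider any real field between them. The annulus $\hat Q\setminus\Lambda_r(z)$ contains a surrounding circuit of plus spins with $\mu_\Lambda^+$-probability at least $\frac78$, by comparison with $h(0)$. It contains one of minus spins with $\mu^-_\Lambda$-probability at least $\frac78$, by comparison with $h(t_1)$. Conditioning on the outermost such circuits, we get $\mu_\Lambda^\pm\{\sigma_x=\pm1\}\ge\frac78\mu_{\hat Q}^\pm\{\sigma_x=\pm1\}$. Hence
\begin{equation}\label{add}
D_x^\Lambda\ge D_x^{\hat Q}-\tfrac14\quad\text{for all fields between $h(0)$ and $h(t_1)$}.
\end{equation}

Consider an effective ring at $(x,t)$ for which $h(t-)$ is good as well, and let $v=v_x^{\hat Q}(h(t-))$. We claim that this ring increases $F_\Lambda$ by at least
\begin{equation}\label{jump}
\eps v/120\ge\eps\lambda\, u_x(h(t-))/120 .
\end{equation}
If $v\le2$, then \eqref{mult} gives $v_x^\Lambda\ge\frac78(1-e^{-v})\ge v/3$, and Lemma~\ref{lemone} applies. If $v>2$, then $\log(e^v-1)\ge v/2$. By the Lipschitz bound in Lemma~\ref{lemone}, $D_x^{\hat Q}$ stays above $\frac12$ while $h_x$ increases by $\eps v/(20\beta)$. This amount is at most $\eps$ by \eqref{vmax}. Along the way $D_x^\Lambda\ge\frac14$ by \eqref{add}, so $F_\Lambda$ increases by at least $\eps v/40$. This proves the claim.

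\smallskip
\emph{Step 4: conclusion.} Let $Y'$ be the part of $Y$ coming from rings with $h(t-)$ good. The compensator formula and \eqref{notgood} give $\E(Y-Y')\le C_K\sqrt\delta$. No ring decreases $F_\Lambda$, and by Lemma~\ref{lemrep}(iii) its total increase is at most $\theta$. So \eqref{jump} gives $Y'\le120/\eps$ whenever $\theta\le\lambda$ and both $h(0)$ and $h(t_1)$ are good. Using the independence of $Y$ and $\theta$, \eqref{Ybig}, \eqref{notgood} and the Cauchy--Schwarz inequality, we obtain
\[
\tfrac12c\sqrt K\le\E\{Y\mathbf 1_{\theta\le\lambda}\}\le120/\eps+C_K\delta^{1/4}.
\]
This is false for $K$ large and then $\delta$ small, both chosen independently of $r$ and $\beta$.
\end{proof}

We fix $K$ and $\delta$, and convert the lemma into a bound for thin rectangles. Let $w\in\Z^2$, let $e,e^\perp$ be an orthonormal basis of $\R^2$, and let $r\ge10$. Let $\mathcal R_r(w,e)$ be the event that $\cK$ contains a path in
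\[
\big\{y:\ |(y-w)\cdot e|\le3r+1,\ |(y-w)\cdot e^\perp|\le r/4\big\}
\]
along which $(y-w)\cdot e$ goes from at most $-3r$ to at least $3r$. Take $z\in\Z^2$ within Euclidean distance $1$ of $w-2re^\perp$. The event $\mathcal R_r(w,e)$ and its three images under quarter turns about $z$ together imply $\mathcal C_r(z)$. The four events have the same averaged probability in $\Lambda_{4Kr}(z)$, and this box is contained in $\Lambda_{5Kr}(w)$. Thus
\begin{equation}\label{rect}
\E\,\bP_{\Lambda_{5Kr}(w)}(\mathcal R_r(w,e))\le1-\delta/4 .
\end{equation}

\paragraph{The multiscale analysis.}
For a large integer $N$ we now take
\[
B=\Lambda_N,\qquad\Lambda=\Lambda_{5N},\qquad A=\Lambda\setminus B,\qquad A'=\{x:3N\le|x|\le4N\},\qquad\ell=\lceil N\log^2N\rceil .
\]
Then $\Lambda_N(x)\subset A$ for $x\in A'$, and $\Lambda\subset\Lambda_{6N}(x)$ for $x\in B$. A \emph{crossing} is a path of $\cK$ in $A'$ from $\{|x|=3N\}$ to $\{|x|=4N\}$. It is \emph{short} if it has at most $\ell$ edges. Let $q=q(h_A)$ be the $\bP_A$-probability that a short crossing exists. The following is a version of the argument of \cite{AB}.

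\begin{lemma}\label{lemtort}
For $N\ge C$ we have $\E\, q\le e^{-c\log^2N}$.
\end{lemma}

\begin{proof}
Distances in this proof are Euclidean. Let $M=\lceil\log^2N\rceil$, and let $\eta\in\,]0,\frac1{81}]$ be a small constant, chosen below. We consider the scales $a=M^i$ with $i\ge1$ and $Ma\le N/3$. Given a path starting at $x_0$, let $x_{j+1}$ be its first point after $x_j$ at distance at least $a$ from $x_j$. The piece from $x_j$ to $x_{j+1}$ is an \emph{$a$-step}. The points $x_j$ and the endpoint form the \emph{skeleton}. The path is an \emph{$a$-run} if it ends at its first point at distance at least $Ma$ from $x_0$, and has at most $(1+\eta)M$ $a$-steps.

We bound the averaged probability that $\cK$ contains an $a$-run with given endpoints $x_0\in A'$ and $y$. Let $e$ be the direction of $y-x_0$. We measure abscissas along $e$ and heights along $e^\perp$, starting from $x_0$. For large $N$, the polygon through the skeleton has length at most $(1+2\eta)Ma$. It advances by at least $Ma$ along $e$. So the total variation of its height is at most
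\[
\big((1+2\eta)^2-1\big)^{1/2}Ma\le3\sqrt\eta\,Ma .
\]

Put $r=20a$, $b=20Kr$ and $n=\lfloor Ma/b\rfloor=\lfloor M/(400K)\rfloor$. For $1\le j\le n$, let $\gamma_j$ be the part of the path from the first skeleton point with abscissa at least $(j-1)b$ to the first with abscissa at least $jb$. We define integers $k_j$, starting from $k_0=0$. If all skeleton points of $\gamma_j$ have height within $2a$ of $k_{j-1}a$, we call $j$ \emph{straight} and set $k_j=k_{j-1}$. Otherwise $k_ja$ is a multiple of $a$ nearest to the final height of $\gamma_j$.

For a non-straight $j$, let $\Delta_j$ be the variation of the height of the polygon from the end of the previous non-straight piece (or from $x_0$) to the end of $\gamma_j$. Then $\Delta_j\ge3a/2$ and $|k_j-k_{j-1}|a\le\Delta_j+a$. Therefore
\begin{equation}\label{record}
\sum_{j\text{ not straight}}\big(1+|k_j-k_{j-1}|\big)\le\frac3a\sum_{j\text{ not straight}}\Delta_j\le9\sqrt\eta\,M .
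\end{equation}

Now fix the set of straight indices and the $k_j$, subject to \eqref{record}. For straight $j$, let $w_j$ be a lattice point nearest to the point with abscissa $(j-\frac12)b$ and height $k_ja$. The height of $\gamma_j$ stays within $3a$ of $k_ja$, so $\mathcal R_r(w_j,e)$ occurs. The boxes $\Lambda_{5Kr}(w_j)$ are disjoint and non-adjacent, and for large $N$ they lie in $\Lambda_{3Ma}(x_0)\subset A$. By Lemma~\ref{lemrep}(ii), the independence of the field and \eqref{rect}, each straight index costs a factor $1-\delta/4$.

To sum over all choices, give each non-straight $j$ the weight $(\delta/16)^{1+|k_j-k_{j-1}|}$ and compensate by \eqref{record}. Since $\sum_{k\in\Z}(\delta/16)^{1+|k|}\le\delta/8$, the probability in question is at most
\[
(16/\delta)^{9\sqrt\eta M}(1-\delta/8)^n\le e^{-cM},
\]
provided $\eta$ is small enough in terms of $K$ and $\delta$. We sum over $x_0$, $y$ and $a$. Outside an event of averaged probability $e^{-c\log^2N}$, no $a$-run in $\cK$ starts in $A'$, at any of our scales.

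In that case, for $i\ge1$ with $M^i\le N/3$, every path of $\cK$ in $A'$ whose endpoints are at distance at least $M^i$ has at least $(1+\eta)^{i-1}M^i$ edges. This is clear for $i=1$. It passes from $i$ to $i+1$ because a path reaching distance $M^{i+1}$ has more than $(1+\eta)M$ steps of size $M^i$. Take the largest such $i$, so that $i\ge c\log N/\log\log N$. A crossing has at least $N/(3M^i)$ steps of size $M^i$. It therefore has at least $\frac N3(1+\eta)^{i-1}>\ell$ edges.
\end{proof}

If all crossings are long, there are many disjoint blocking sets, and one of them must be cheap. This improves on the bound for $\theta$ obtained from concentric squares.

\begin{lemma}\label{lemtension}
Let $N\ge C$ and $V=\sum_{x\in A'}v_x^A$. If $q\le\frac14$, then
\[
\theta\le\frac{CV}{N\log N}+2q .
\]
\end{lemma}

\begin{proof}
Let $\cK'$ be the set of sites of $\cK$ in $A'$. By Lemma~\ref{lemrep}(i), its cardinality has mean at most $V$ under $\bP_A$. Every open path from $B$ to $\Lambda^c$ contains a crossing. If there is a crossing but no short one, then $|\cK'|\ge\ell$. Hence $1-e^{-\theta}\le V/\ell+q$. If $V\le\ell/4$, this gives $\theta\le2V/\ell+2q$, and we are done.

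Suppose $V>\ell/4$. Let $n=|A'|$, and give each $S\subset A'$ the weight $W(S)=\sum_{x\in S}(v_x^A+\log n)$. The mean of $W(\cK')$ is at most $2V\log n$. So with probability at least $\frac12$ there is no short crossing and $W(\cK')\le8V\log n$.

On this event, consider the graph induced by $\cK$ on $\cK'$. For $k=1,\dots,\ell$, take the set of its sites at graph distance $k$ from $\cK'\cap\{|x|=3N\}$. These sets are disjoint, and each of them blocks. Hence some $S\subset A'$ with $W(S)\le R:=8V\ell^{-1}\log n$ blocks. By Lemma~\ref{lemrep}(iv),
\[
\frac12\le\sum_{S:\,W(S)\le R}\bP_A\{S\text{ blocks}\}\le e^{R-\theta}\sum_{S\subset A'}n^{-|S|}\le e^{R-\theta+1}.
\]
Thus $\theta\le R+2\le R+8V/\ell$, and the lemma follows.
\end{proof}

We can now compare two scales. For $\lambda\ge1$ let
\[
f_\lambda(N)=\E\min\big(1,v_0^{\Lambda_N}/\lambda\big),\qquad p_\lambda(N)=\P\big\{v_0^{\Lambda_N}>\lambda\big\}.
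\]
Both are non-increasing in $N$. Let $\mathcal G$ be the event that $q\le\frac14$ and $v_x^A\le\lambda$ for all $x\in A'$. It depends only on $h_A$. By Lemma~\ref{lemrep}(ii),
\[
\P(\mathcal G^c)\le4\,\E\, q+CN^2p_\lambda(N),\qquad\E\{V\mathbf 1_{\mathcal G}\}\le C\lambda N^2f_\lambda(N).
\]
Lemmas~\ref{lemrep}(ii) and~\ref{lemsperner} give
\[
f_\lambda(6N)\le\frac1{|B|}\sum_{x\in B}\E\min\big(1,v_x^\Lambda/\lambda\big)\le\P(\mathcal G^c)+\frac C{\lambda N}\,\E\{\theta\mathbf 1_{\mathcal G}\}.
\]
Inserting Lemmas~\ref{lemtort} and~\ref{lemtension}, we get for $N\ge C$
\begin{equation}\label{recursion}
f_\lambda(6N)\le\frac C{\log N}f_\lambda(N)+CN^2p_\lambda(N)+Ce^{-c\log^2N}.
\end{equation}
We apply \eqref{recursion} $\lfloor\log_6N\rfloor$ times, starting from $f_\lambda(N)\le1$. All the scales involved are at most $N^2$, and $(C/\log N)^{\lfloor\log_6N\rfloor}$ decays faster than any power of $N$. We have proved the following.

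\begin{proposition}\label{prop}
For every non-degenerate $\nu$ and every $P>0$ there is $N_0=N_0(\nu,P)$ such that
\begin{equation}
f_\lambda(N^2)\le N^5p_\lambda(N)+N^{-P}
\end{equation}
for all integers $N\ge N_0$, all $\lambda\ge1$, and all $\frac1{16}\le\beta<\infty$.
\end{proposition}

To pass to exponential decay we use a finite volume criterion (cf.\ \cite{AP,DX}). For an integer $L\ge2$,
\begin{equation}\label{criterion}
8L\,m(L)\le8^{-81}\quad\Longrightarrow\quad m(R)\le8\cdot2^{-R/L}\ \text{ for all $R\ge0$}.
\end{equation}
Indeed, let $\mathcal E(z)$ be the event that $\cK$ meets $\{x:|x-z|=L\}$. By Lemma~\ref{lemrep}, its averaged probability in $\Lambda_{2L}(z)$ is at most $8Lm(L)$. We may assume that $n=\lfloor R/L\rfloor-2\ge1$. An open path from $0$ to $\Lambda_R^c$ visits all the cells of some self-avoiding chain of $n$ adjacent cells $z+[0,L[^2$, $z\in L\Z^2$, starting at $z=0$. There are at most $4^n$ such chains. For each cell of the chain, $\mathcal E(z)$ occurs and $\Lambda_{2L}(z)\subset\Lambda_R$. Among these boxes we can select at least $n/81$ that are disjoint and non-adjacent. By Lemma~\ref{lemrep}(ii) and independence, $m(R)\le4^n8^{-n}$, which proves \eqref{criterion}.

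\begin{proof}[Proof of Theorem~\ref{thm1}]
Take $\lambda=20\beta$, so that $p_\lambda=0$ by \eqref{vmax}. Proposition~\ref{prop} with $P=3$ gives $m(N^2)\le20\beta f_\lambda(N^2)\le20\beta N^{-3}$. So \eqref{criterion} applies with $L=N^2$ once $N$ is large.
\end{proof}

For Theorem~\ref{thm2} we must bring $v$ down from order $\beta$ to order one within a number of scales that does not depend on $\beta$. This is possible because, with high probability, $v$ lies in one of a bounded number of ranges whose endpoints have polynomially bounded ratio.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $b_1=1$, and let $b_2,\dots,b_k$ be the atoms of $\nu$, with $k=1$ if there are none. Put
\[
P=\frac{14+k(4k+6)}\alpha,\qquad N_j=N^{2^j},\qquad L=N_{k+2},\qquad\z@placeholder
\]
where $N$ is large, depending only on $\nu$. Let $\mathcal S$ be the set of sums $\sum_in_ib_i$ with $n_i\in\Z$ and $|n_i|\le L^3$.

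\smallskip
\emph{Step 1: excitation energies.} Consider a box $\Lambda=\Lambda_{N'}$ with $N'\le L$, and write $v=v_0^\Lambda$. For the boundary condition $\pm$, let $e^\pm\ge0$ be the minimal energy subject to $\sigma_0=\mp1$, minus the unconstrained minimum. Let $w=\min(e^+,e^-)$. By \eqref{oneminusD}, $|v-\beta w|\le(|\Lambda|+1)\log2\le L^3/2$. Hence
\begin{equation}\label{vw}
v>L^3\quad\Longrightarrow\quad\beta w/2\le v\le2\beta w .
\end{equation}

Call $y\in\Lambda$ \emph{resonant} if $h_y$ is not an atom of $\nu$ and, for one of the two boundary conditions, the minimal energies subject to $\sigma_y=1$ and to $\sigma_y=-1$ differ by at most $L^{-P}$. This difference is $-2h_y$ plus a function of the other fields. So a resonant site exists with probability at most
\[
C|\Lambda|L^{-\alpha P}\le\zeta:=L^{3-\alpha P}.
\]
Suppose there is none and $w\le L^{-P}$. Then the two minimizers whose energies differ by $w$ agree at every site where the field is not an atom. Thus, with probability at least $1-\zeta$,
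\begin{equation}\label{wS}
w\le L^{-P}\quad\Longrightarrow\quad w\in\mathcal S .
\end{equation}

\smallskip
\emph{Step 2: $\mathcal S$ has few orders of magnitude.} (A related counting argument appears in \cite{R}.) Put $s_0=10$, $\Gamma_0=10L^P$, and $\Gamma_j=L^{4k}$ for $j\ge1$. Let $s_{j+1}$ be the largest element of $\mathcal S\cap[0,s_j/\Gamma_j]$. We claim that $s_{k+1}=0$.

Otherwise $s_1,\dots,s_{k+1}$ are all positive. Their coefficient vectors in $\Z^k$ are linearly dependent. By Cramer's rule, $\sum_jc_js_j=0$ for some integers $c_j$, not all zero, with $|c_j|\le k!\,L^{3k}$. For the first $j$ with $c_j\ne0$ this gives $s_j\le k\cdot k!\,L^{3k}L^{-4k}s_j$, which is impossible for large $L$.

\smallskip
\emph{Step 3: descent.} Let $\lambda_j=\max(L^3,2\beta s_j)$. Suppose that \eqref{wS} holds and $v>\lambda_{j+1}$. Then $w>s_{j+1}$ by \eqref{vw}. Since $s_j/\Gamma_j\le L^{-P}$, \eqref{wS} and the definition of $s_{j+1}$ force $w>s_j/\Gamma_j$. Using \eqref{vw} again, we get $v>\lambda_j/(4\Gamma_j)$. By Markov's inequality,
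\begin{equation}\label{descent}
p_{\lambda_{j+1}}(N')\le\zeta+4\Gamma_jf_{\lambda_j}(N')\quad\text{for $N'\le L$ and $0\le j\le k$}.
\end{equation}

Let $g_j=f_{\lambda_j}(N_{j+1})$. We apply Proposition~\ref{prop} with the exponent $2^{k+3}P$, so that its last term is at most $L^{-2P}$ at every scale $N_j$. Since $\lambda_0\ge20\beta$, we have $p_{\lambda_0}=0$. With \eqref{descent} we obtain
\[
g_0\le L^{-2P},\qquad g_{j+1}\le L^5(\zeta+4\Gamma_jg_j)+L^{-2P}\quad(0\le j\le k).
\]
For large $L$ this gives $g_1\le L^6\zeta$, and then $g_{k+1}\le L^{6+k(4k+6)}\zeta$. Now $\lambda_{k+1}=L^3$ and $D\le\min(1,v)$, so
\[
m(L)\le L^3g_{k+1}\le L^{12+k(4k+6)-\alpha P}=L^{-2}.
\]
Thus \eqref{criterion} applies at a scale $L$ depending only on $\nu$, for all $\frac1{16}\le\beta<\infty$. Together with the bound $m(R)\le(3/4)^R$ for $\beta\le\frac1{16}$, this proves \eqref{decay} uniformly in $\beta<\infty$. The case $\beta=\infty$ follows by bounded convergence in each fixed box.
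\end{proof}

\end{document}
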